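\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\BPFA}{\mathsf{BPFA}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\dom}{\operatorname{dom}}

\title{The Periodic Pattern of Scales Implies $\bD^1_2$-Determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove in $\ZFC$ that if $\bP^1_3$ and $\bP^1_5$ have the scale property, then $\bD^1_2$-determinacy holds. No regularity property and no large cardinal is assumed. So the pattern of scales given by projective determinacy yields an inner model with a Woodin cardinal, and it cannot be forced over $L$.
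\end{abstract}

\section{Introduction}

A \emph{norm} on a set $A$ of reals is a map $\varphi$ from $A$ into the ordinals. Putting $\varphi(y)=\infty$ for $y\notin A$, we attach to it the relations
\[ x\le^* y \Leftrightarrow x\in A\wedge\varphi(x)\le\varphi(y),\qquad x<^* y \Leftrightarrow x\in A\wedge\varphi(x)<\varphi(y). \]
It is a \emph{$\Gamma$-norm} if both relations are in $\Gamma$. A \emph{scale} on $A$ is a sequence $(\varphi_j\mid j<\omega)$ of norms with the following property: if $x_i\in A$ converge to $x$ and each sequence $(\varphi_j(x_i)\mid i<\omega)$ is eventually equal to some $\lambda_j$, then $x\in A$ and $\varphi_j(x)\le\lambda_j$ for all $j$.

\begin{definition}[Scale Property]
A boldface projective pointclass $\Gamma$ has the prewellordering property if every set in $\Gamma$ carries a $\Gamma$-norm. It has the scale property if every set in $\Gamma$ carries a scale consisting of $\Gamma$-norms.
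\end{definition}

Scales are the classical source of uniformizing functions. $\ZFC$ proves the scale property for $\bP^1_1$ and $\bS^1_2$, which gives Kondo's theorem. In $L$, the good wellorder used by Addison \cite{Addison} puts the scale property on the $\Sigma$-side at every higher level. By Moschovakis's Second Periodicity Theorem \cite[6C]{Mo}, $\bD^1_{2n}$-determinacy gives it to $\bP^1_{2n+1}$ and $\bS^1_{2n+2}$. We call the assertion that every $\bP^1_{2n+1}$ has the scale property the \emph{periodic pattern of scales}.

For uniformization, forcing has reproduced much of both pictures. Hoffelner obtained the $L$-like pattern together with $\BPFA$ \cite{HoBPFA}. He also forced $\Pi^1_3$-uniformization over $L$ \cite{HoUnif}, and recently $\Pi^1_n$-uniformization for each fixed $n\geq3$ \cite{HoSep}. He asks there whether the whole periodic pattern of uniformization can be forced over $L$ \cite[Question 3]{HoSep}. Behind these results lies the question of how much of the structure theory of the projective sets really depends on determinacy. We show that the periodic pattern of scales does.

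\begin{theorem}\label{main}
Suppose that $\bP^1_3$ has the scale property, and that at least one of the following holds.
\begin{enumerate}
\item $\bP^1_5$ has the scale property.
\item The cofinality of $\boldsymbol{\delta}^1_3$ is not $\omega_1$.
\end{enumerate}
Then every real has a sharp and $\bD^1_2$-determinacy holds.
\end{theorem}

So under either condition, the scale property for $\bP^1_3$ is equivalent to $\bD^1_2$-determinacy. In particular the periodic pattern of scales implies that there is an inner model with a Woodin cardinal. It fails in every model without $0^\#$, hence in all set-generic extensions of $L$, whatever large cardinals $L$ has.

The closest earlier results come from the twelfth Victoria Delfino problem, which asked whether $\PD$ follows from projective uniformization together with measurability and the Baire property of all projective sets (see \cite{CL}). Woodin \cite{Woodin} derived sharps from these hypotheses, and Steel showed that they do not imply $\PD$. Steel also proved the following, which we state relativized to the base of a cone.

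\begin{theorem}[Steel, {\cite[Corollary 7.14]{Steel}}]\label{steel}
If every real has a sharp and $\Sigma^1_3(x)$ has the separation property for every $x$ in some Turing cone, then $\bD^1_2$-determinacy holds.
\end{theorem}

Thus our task is to produce sharps. Woodin's argument needs regularity properties, both to obtain generic reals and to make $\omega_1$ large in the relevant inner models. We have none, and we proceed differently. If some real has no sharp, a scale and the covering lemma give a projective choice of one code for each countable ordinal. We then show that such a choice is incompatible with scales on the $\Pi$-side. The incompatibility appears at the third level or at the fifth, according to whether the chosen codes are bounded in a $\bP^1_3$-norm.

The rest of this section collects consequences of the prewellordering property. The main one, Lemma \ref{select}, extends Hoffelner's theorem that a $\bD^1_k$ wellorder of the reals rules out $\bP^1_k$-reduction \cite{HoDelfino}. Section 2 represents projective sets by closed conditions on functions from $\omega_1$ to $\omega_1$. Section 3 proves the incompatibility, and Section 4 proves Theorem \ref{main}.

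\subsection{Separating invariant sets}

Fix $k\ge3$ and write $\bS,\bP,\bD$ for $\bS^1_k,\bP^1_k,\bD^1_k$. Our sets lie in finite products of $\omega$, $2^\omega$ and $\omega^\omega$, and $p\res n$ is formed coordinatewise. A function is $\bD$ if its domain and its graph are. All three classes are closed under substitution of such functions.

For the rest of Section 1 we assume that $\bP$ has the prewellordering property. The following facts are standard; see \cite[3H, 4B, 4C]{Mo} and \cite[35.10]{Ke}.

\begin{itemize}
\item[(P1)] If $P$ carries a $\bP$-norm and $c\in P$, then
\[ P_c=\{x\mid x\le^*c\}=\{x\mid\neg\, c<^*x\} \]
is $\bD$. If $P\notin\bS$, then every countable subset of $P$ is contained in some $P_c$.
\item[(P2)] For $X_0,X_1\in\bS$ there are $\bS$-sets $U_i\supseteq X_i$ which cover the space and satisfy $U_0\cap U_1=X_0\cap X_1$. This is $\bP$-reduction, applied to the complements.
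\item[(P3)] (Recursion theorem.) For $\Gamma\in\{\bS,\bP\}$ and each space $\mathcal X$ there is a set $W\subseteq2^\omega\times\mathcal X$ in $\Gamma$ such that for every $R\subseteq2^\omega\times\mathcal X$ in $\Gamma$, some $\varepsilon$ satisfies $R_\varepsilon=W_\varepsilon$.
\item[(P4)] A $\bS$-relation $V$ with finite sections is contained in a $\bD$-relation with finite sections.
\end{itemize}

To see (P4), take a $\bP$-norm on the complement of $V$ and put $V^z=\{z'\mid\neg\, z'<^*z\}$. This set is $V$ if $z\in V$, and it is a $\bD$-superset of $V$ otherwise. If all these supersets have an infinite section, then the complement of $V$ is the $\bS$-set $\{z\mid V^z\text{ has an infinite section}\}$, so $V$ itself is $\bD$.

The next lemma is proved by the usual iteration for invariant separation.

\begin{lemma}\label{invsep}
Let $E$ be a $\bD$ equivalence relation on a $\bD$-set, and let $X_0,X_1$ be $E$-invariant $\bS$-sets. There are $\bS$-sets $U_i\supseteq X_i$ such that every $E$-class disjoint from $X_0\cap X_1$ is contained in one of $U_0,U_1$ and disjoint from the other. In particular, disjoint invariant $\bS$-sets are separated by an invariant $\bD$-set.
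\end{lemma}

\begin{proof}
Let $X_0^0=X_0$. Given $X_0^n$, apply (P2) to $X^n_0,X_1$ to get $U^n_0,U^n_1$, and let $X_0^{n+1}$ be the $E$-saturation of $U^n_0$. Put $U_0=\bigcup_nX_0^n$ and $U_1=\bigcap_nU^n_1$.

Let $c$ be a class disjoint from $X_0\cap X_1$. If $c\subseteq X_1$, then by induction $c$ is disjoint from all $X^n_0$ and $U^n_0$. So $c\subseteq U_1\setminus U_0$. If $c\cap X_1=\emptyset$, then $U^n_0$ and $U^n_1$ partition $c$ for every $n$. If some $U_0^n$ meets $c$, then $c\subseteq X_0^{n+1}\subseteq U_0^{n+1}$, so $c\subseteq U_0\setminus U_1$. Otherwise $c\subseteq U_1\setminus U_0$.
\end{proof}

\subsection{Witnesses indexed by ordinals}

An \emph{indexed family} consists of a $\bD$ prewellordering $\le$ of a $\bD$-set $D$ and a $\bD$-function $\kappa:D\to2^\omega$ which is constant on the classes of the associated equivalence relation $\equiv$. It is not clear that the least index of a real in such a family can be found in a $\bD$ way. We can still select witnesses from the family, provided we accept witnesses which lie outside it.

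\begin{lemma}\label{select}
Let $(D,\le,\kappa)$ be an indexed family and let $B$ be a $\bD$-relation. There is a $\bD$-set $S$ with
\[ \{x\mid\exists t\in D\; B(x,\kappa(t))\}\subseteq S\subseteq\{x\mid\exists y\in2^\omega\; B(x,y)\}. \]
\end{lemma}

\begin{proof}
Let $W\in\bS$ be as in (P3), for the space of triples $(x,t,y)$. For $i<2$ let $X_i$ be the set of $(\varepsilon,x,t,n)$ with $t\in D$ such that
\[ \exists t'<t\;\exists y\;\big(W(\varepsilon,x,t',y)\wedge B(x,y)\wedge y(n)=i\big). \]
These sets are invariant under replacing $t$ by an equivalent index. Let $U_0,U_1$ be given by Lemma \ref{invsep}. Let $R(\varepsilon,x,t,y)$ say that $t\in D$ and that there is $v\in2^\omega$ such that
\begin{itemize}
\item $(\varepsilon,x,t,n)\in U_{v(n)}$ for all $n$, and
\item either $B(x,v)$ and $y=v$, or $\neg B(x,v)$ and $y=\kappa(t)$.
\end{itemize}
This is $\bS$. Fix $\varepsilon$ with $R_\varepsilon=W_\varepsilon$, and fix $x$. We claim that for each $t\in D$:
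\begin{itemize}
\item[(a)] there is exactly one $y=g(t)$ with $W(\varepsilon,x,t,y)$, and it depends only on the class of $t$;
\item[(b)] at most one real in $\{g(t')\mid t'\le t\}$ lies in $B_x$;
\item[(c)] if $\kappa(t)\in B_x$, then $g(t)\in B_x$.
\end{itemize}
Suppose this holds below $t$. Then at most one real $y_0\in B_x$ has the form $g(t')$ with $t'<t$. So no $(\varepsilon,x,t,n)$ lies in $X_0\cap X_1$. Hence there is exactly one $v$ as in the first clause. It depends only on the class of $t$, and it equals $y_0$ if $y_0$ exists. Now (a)--(c) follow from the second clause.

Let $Y(x,y)$ say that $B(x,y)$ and $W(\varepsilon,x,t,y)$ for some $t\in D$. By (b), $Y$ is a partial function with a $\bS$ graph. By (c), its domain contains the left-hand set in the lemma. Separate the two disjoint $\bS$-sets $\{(x,n)\mid\exists y\,(Y(x,y)\wedge y(n)=i)\}$, $i<2$, by a $\bD$-set. This gives a total $\bD$-function $Y^*$ extending $Y$. Put $S=\{x\mid B(x,Y^*(x))\}$.
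\end{proof}

Every $\bS$-set is the projection of a $\bD$-set, and $\bS\neq\bD$. So we obtain:

\begin{corollary}\label{notall}
No indexed family contains every element of $2^\omega$.
\end{corollary}

\subsection{Names for countable ordinals}

Let $\WO$ be the set of reals coding a wellorder of $\omega$ or of a natural number, and let $|w|$ be the order type of $w\in\WO$.

\begin{definition}
A transversal is a set $Z\subseteq\WO$ which contains, for each $\alpha<\omega_1$, exactly one real $w_\alpha$ of type $\alpha$. For infinite $\alpha$ we let $e_\alpha:\omega\to\alpha$ be the bijection which sends $m$ to its rank in $w_\alpha$.
\end{definition}

Suppose that a $\bD$ transversal is fixed. A relation involving countable ordinals is then called $\bD$ (or $\bS$, or $\bP$) if it is so when each $\alpha$ is replaced by its \emph{name} $w_\alpha$. Finite sequences, finite sets and finite functions of countable ordinals are coded by single ordinals through G\"odel pairing. These coding operations are $\bD$, as are the order on $\omega_1$ and the map $(\alpha,m)\mapsto e_\alpha(m)$. A quantifier over the ordinals below a given one is a number quantifier. Unbounded quantifiers are handled by Lemma \ref{select}, applied with $D=Z$ and $\kappa$ the identity.

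\begin{corollary}\label{quant}
If there is a $\bD$ transversal, then $\bD$ is closed under $\exists\alpha<\omega_1$ and $\forall\alpha<\omega_1$.
\end{corollary}

\section{Closed representations}

Fix a $\bD^1_k$ transversal. We write $q=(x,y)$ for the points of $2^\omega\times2^\omega$.

\begin{definition}
A closed representation of $C\subseteq2^\omega\times2^\omega$ at level $k$ is a pair $(\mathcal V,F)$ as follows.
\begin{enumerate}
\item $\mathcal V$ is a $\bD^1_k$-set of pairs $(s,f)$, where $s\in(2\times2)^{<\omega}$ and $f$ is a finite partial function from $\omega_1$ to $\omega_1$. It is closed under restricting $s$ and restricting $f$.
\item Call $G:\omega_1\to\omega_1$ a witness for $q$ if $(q\res n,G\res a)\in\mathcal V$ for all $n$ and all finite $a\subseteq\omega_1$. Every $q$ which has a witness lies in $C$.
\item $F:C\times\omega_1\to\omega_1$ is $\bD^1_k$, and $F_q=F(q,\cdot)$ is a witness for each $q\in C$.
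\end{enumerate}
\end{definition}

We use Shoenfield's normal form. For each $\bP^1_2$-set $R\subseteq(2^\omega)^l$ there is a tree $T$ on $2^l\times\omega_1$, whose membership relation is $\bD^1_2$ in codes for the ordinals, such that $p\in R$ if and only if the trees
\[ T^\alpha_p=\{\sigma\in\alpha^{<\omega}\mid(p\res|\sigma|,\sigma)\in T\},\qquad\alpha<\omega_1, \]
are all wellfounded. Each $T^\alpha_p$ is countable, so its ranks are countable ordinals.

\begin{lemma}\label{rep2}
If there is a $\bD^1_3$ transversal, then every $\bP^1_2$-set $C$ has a closed representation at level $3$.
\end{lemma}

\begin{proof}
Let $T$ be the tree for $C$. For $q\in C$ let $F_q\langle\alpha,\sigma\rangle$ be the rank of $\sigma$ in $T^\alpha_q$. At all other arguments let $F_q$ be $0$. Put $(s,f)\in\mathcal V$ if
\[ f\langle\alpha,\sigma'\rangle<f\langle\alpha,\sigma\rangle \]
whenever both sides are defined, $\sigma\subsetneq\sigma'\in\alpha^{<\omega}$, $|\sigma'|\le|s|$ and $(s\res|\sigma'|,\sigma')\in T$. A witness for $q$ provides a rank function for each $T^\alpha_q$, so the requirements hold.
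\end{proof}

The same can be done two levels higher if a complete $\bP^1_3$-set is exhausted in $\omega_1$ many definable steps.

\begin{lemma}\label{rep4}
Suppose that $\bP^1_3$ has the scale property and that there is a $\bD^1_5$ transversal. Let $P\subseteq2^\omega$ be a complete $\bP^1_3$-set with a $\bP^1_3$-norm. Suppose that $\theta\mapsto c_\theta$ is a $\bD^1_5$-function from $\omega_1$ to $P$ with $P=\bigcup_{\theta<\omega_1}P_{c_\theta}$. Then every $\bP^1_4$-set $C$ has a closed representation at level $5$.
\end{lemma}

\begin{proof}
Choose a continuous $h_0$ such that $q\notin C$ if and only if $\exists u\;h_0(q,u)\in P$. The relation $\forall u\;(c<^*h_0(q,u))$ is $\bP^1_3$ in $(q,c)$, so it has the form $h_1(q,c)\in P$ for a continuous $h_1$. For $c\in P$ it says that no $h_0(q,u)$ lies in $P_c$. Using $P=\bigcup_\theta P_{c_\theta}$ twice, we get
\[ q\in C\iff\forall\theta\;\; h_1(q,c_\theta)\in P\iff\forall\theta\;\exists\eta\;\;\neg\,c_\eta<^*h_1(q,c_\theta). \]
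The last matrix is $\bS^1_3$ in $(q,c_\theta,c_\eta)$. So there is a $\bP^1_2$-relation $R$ with
\begin{equation}\label{pi4}
q\in C\iff\forall\theta<\omega_1\;\exists\eta<\omega_1\;\exists v\in2^\omega\;R(q,c_\theta,c_\eta,v).
\end{equation}
Let $T$ be the Shoenfield tree for $R$. The scale property gives a function with $\bP^1_3$ graph which uniformizes $R$ in the variable $v$ \cite[4E]{Mo}.

For $q\in C$ and $\theta<\omega_1$, let $\eta$ be least as in (\ref{pi4}), and let $v$ be given by the uniformizing function. Put
\[ F_q\langle0,\theta\rangle=\eta,\qquad F_q\langle1,\theta,i\rangle=v(i),\qquad F_q\langle2,\theta,\alpha,\sigma\rangle=\text{the rank of $\sigma$ in }T^\alpha_{(q,c_\theta,c_\eta,v)}, \]
and let $F_q$ be $0$ elsewhere. This function is $\bD^1_5$.

Put $(s,f)\in\mathcal V$ if $f$ takes only the values $0$ and $1$ at arguments $\langle1,\theta,i\rangle$, and if
\[ f\langle2,\theta,\alpha,\sigma'\rangle<f\langle2,\theta,\alpha,\sigma\rangle \]
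whenever $\sigma\subsetneq\sigma'\in\alpha^{<\omega}$, $n=|\sigma'|\le|s|$, all values of $f$ mentioned here are defined, and
\[ \big(s\res n,\;c_\theta\res n,\;c_{f\langle0,\theta\rangle}\res n,\;(f\langle1,\theta,i\rangle)_{i<n},\;\sigma'\big)\in T. \]
Then $\mathcal V$ is $\bD^1_5$ and $F_q$ is a witness for $q$. Conversely, any witness for $q$ supplies for each $\theta$ an ordinal $\eta$, a real $v$ and rank functions which verify $R(q,c_\theta,c_\eta,v)$.
\end{proof}

\section{Transversals against scales}

\begin{theorem}\label{cover}
Let $k\ge3$. Suppose that $\bP^1_k$ has the scale property and that there is a $\bD^1_k$ transversal. If $C\in\bP^1_{k-1}$ has a closed representation at level $k$, then $\{x\mid\exists y\;(x,y)\in C\}$ is $\bD^1_k$.
\end{theorem}

Throughout this section we assume the hypotheses on $k$, and we use Corollary \ref{quant} without further mention. Every $\bD$-set $X$ carries a scale $(\varphi_j)$ for which $\varphi_j(p)\le\varphi_j(p')$ is a $\bD$-relation on $\omega\times X\times X$; any scale of $\bP$-norms will do. We call these \emph{$\bD$-scales}.

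\subsection{The strategy}

For a tree $\tau$ on $2\times2\times\omega$ let $p[\tau]$ be the analytic set $\{q\mid\exists r\;(q,r)\in[\tau]\}$. We identify such trees with elements of $2^\omega$. We will find an indexed family of trees $\tau_t$ such that
\begin{equation}\label{goal}
\text{for every $q\in C$ there is $t$ with }q\in p[\tau_t]\subseteq C.
\end{equation}
This suffices. Let $B(x,\tau)$ say that $\tau$ is a tree, $p[\tau]\subseteq C$ and $\exists y\;(x,y)\in p[\tau]$. Then $B$ is $\bD$, because $C\in\bP^1_{k-1}$. By (\ref{goal}), the two outer sets in Lemma \ref{select} both equal the projection of $C$.

The trees come from compactness: if the witnesses $F_q$ of a set of points take only finitely many values at each coordinate, then every limit of these points has a witness. We first prove a dichotomy between having enough such finite bounds and having a countable system in which some coordinate can always be given infinitely many values. To exclude the second alternative, we attach to each $q$ an auxiliary real which such a system would allow us to defeat.

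\subsection{A dichotomy}

Let $X$ be a $\bD$-set and let $H:X\times\omega_1\to\omega_1$ be a $\bD$-function. Fix a $\bD$-scale $(\varphi_j)$ on $X$ and a $\bD$-scale $(\chi_j)$ on the set
\[ \{(p,w_u,w_\gamma)\mid p\in X,\ H_p(u)=\gamma\}. \]
Write $\chi_j(p,u)$ for $\chi_j(p,w_u,w_{H_p(u)})$.

A \emph{node} is a triple $t=(a,n,p)$ with $a\subseteq\omega_1$ finite, $n<\omega$ and $p\in X$. We call $a$ its set of \emph{coordinates}, $n$ its \emph{length} and $(a,n)$ its \emph{level}. The \emph{data} of $p$ at level $(a,n)$ form the finite tuple
\[ p\res n,\qquad\varphi_j(p)\ \ (j<n),\qquad H_p(u)\ \ (u\in a),\qquad\chi_j(p,u)\ \ (u\in a,\ j<n). \]
We say that $t$ \emph{assigns} the value $H_p(u)$ to $u\in a$. A node $(a',n',p')$ \emph{extends} $t$ if $a\subseteq a'$, $n\le n'$, and $p'$ has the same data as $p$ at level $(a,n)$. Order the set $D$ of nodes first by the ordinal coding the level and then lexicographically by the data. This is a $\bD$ prewellordering, and extension is a $\bD$-relation which is invariant under $\equiv$.

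The limit property of the two scales gives the following.
\begin{itemize}
\item[(L)] Suppose that $t_i=(a_i,n_i,p_i)$, that each $t_{i+1}$ extends $t_i$, and that $n_i\to\infty$. Then the $p_i$ converge to some $p\in X$. For all $i$ we have $p\res n_i=p_i\res n_i$, and $H_p(u)=H_{p_i}(u)$ for $u\in a_i$.
\end{itemize}

The next lemma is a relative of the Hurewicz-type dichotomies in \cite{KeSmall}. The derivative which usually proves such results is replaced by the recursion theorem, in the style of Moschovakis.

\begin{lemma}\label{dich}
At least one of the following holds.
\begin{itemize}
\item[(A)] There are an invariant $\bD$-set $D_0\subseteq D$ and finite sets $h_t(u)\subseteq\omega_1$, for $t\in D_0$ and $u<\omega_1$, with these properties. The relation $\gamma\in h_t(u)$ is $\bD$ and invariant in $t$. For each $p\in X$ there is $t\in D_0$ with $H_p(u)\in h_t(u)$ for all $u$.
\item[(B)] There are an infinite $\alpha<\omega_1$ and a nonempty countable set $\mathcal S$ of nodes, all with coordinates below $\alpha$, such that for each $t\in\mathcal S$:
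\begin{itemize}
\item[(B1)] for all $u<\alpha$ and $n<\omega$, some extension of $t$ in $\mathcal S$ has length at least $n$ and has $u$ as a coordinate;
\item[(B2)] for some $u<\alpha$, the extensions of $t$ in $\mathcal S$ assign infinitely many values to $u$.
\end{itemize}
\end{itemize}
\end{lemma}

\begin{proof}
Let $W\in\bP$ be as in (P3) for the space containing $D$, and fix a $\bP$-norm on $W$. For a real $\varepsilon$ and nodes $t',t$ put
\[ t'\ll t\iff(\varepsilon,s')<^*(\varepsilon,s)\text{ for all }s'\equiv t'\text{ and all }s\equiv t. \]
This relation is $\bP$ in $(\varepsilon,t',t)$, invariant and wellfounded. Let $N_t$ be the set of extensions $t'$ of $t$ with $\neg\,t'\ll t$. Then ``$t'\in N_t$'' is $\bS$.

For $t=(a,n,p)$ let $a^+$ be the least ordinal above all members of $a$, and define:
\begin{itemize}
\item $t$ is \emph{dead} if there are $n'\ge n$ and a finite $a'$ with $a\subseteq a'\subseteq a^+$ such that $N_t$ has no node of level $(a',n')$;
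\item $t$ is \emph{small} if for each $u<\omega_1$ the set $V_t(u)$ of values assigned to $u$ by members of $N_t$ is finite.
\end{itemize}
Both properties are invariant and $\bP$ in $(\varepsilon,t)$. For the first, note that the quantifier over $a'$ is a number quantifier, since $a'\subseteq a^+$. By (P3) we fix $\varepsilon$ such that $Y=W_\varepsilon$ is the set of nodes which are dead or small. Then $Y$ is invariant.

\emph{Suppose that $Y\ne D$.} If $t\notin Y$, then $t'\ll t$ holds exactly for $t'\in Y$. So $N_t$ consists of the extensions of $t$ outside $Y$. Choose a nonempty countable set $\mathcal S_0\subseteq D\setminus Y$ which contains, for each of its members, extensions witnessing that this member is neither dead nor small. For $t\in\mathcal S_0$ let $\alpha(t)$ be the supremum of $(a')^+$ over the extensions $(a',n',p')$ of $t$ in $\mathcal S_0$. Choose $t_0$ such that $\alpha=\alpha(t_0)$ is least, and let $\mathcal S$ consist of the extensions of $t_0$ in $\mathcal S_0$. Then $\alpha(t)=\alpha$ for all $t\in\mathcal S$.

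Clause (B2) holds because no member of $\mathcal S$ is small. For (B1), first extend $t$ to a node with $(a')^+>u$, and then use that this node is not dead. Finally $\alpha$ is infinite, since otherwise (B1) would give a node having all $u<\alpha$ as coordinates, contrary to (B2).

\emph{Suppose that $Y=D$.} The nodes which are not dead and the nodes which are not small form disjoint invariant $\bS$-sets. By Lemma \ref{invsep} there is an invariant $\bD$-set $D_0$ of small nodes which contains all nodes that are not dead. The relation
\[ V=\{(t,u,\gamma)\mid t\in D_0,\ \gamma\in V_t(u)\} \]
is $\bS$ and invariant in $t$, and it has finitely many $\gamma$ for each $(t,u)$. By (P4) it lies in a $\bD$-relation $V'$ with the same finiteness property. So it lies in the invariant $\bP$-relation $\{(t,u,\gamma)\mid\forall s\equiv t\;(s,u,\gamma)\in V'\}$. By Lemma \ref{invsep} there is an invariant $\bD$-relation between the two. Let $h_t(u)$ be its sections.

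Given $p\in X$, choose $t$ which is $\ll$-minimal among the nodes with last component $p$. Every extension of $t$ with last component $p$ is in $N_t$. So $t$ is not dead, whence $t\in D_0$, and $H_p(u)\in V_t(u)\subseteq h_t(u)$ for all $u$.
\end{proof}

\subsection{Proof of Theorem \ref{cover}}

Let $(\mathcal V,F)$ be a closed representation of $C$. The transversal turns countable pieces of $F_q$ into reals. For $q\in C$ and infinite $\alpha,\beta<\omega_1$ put
\[ g^{\alpha,\beta}_q(m)=\begin{cases}e_\beta^{-1}\big(F_q(e_\alpha(m))\big)&\text{if }F_q(e_\alpha(m))<\beta,\\0&\text{otherwise.}\end{cases} \]
Write $g_q^\beta$ for $g_q^{\beta,\beta}$, and put
\[ G^\alpha_q(m)=\max\{g^\beta_q(m)\mid\beta\in\{e_\alpha(0),\dots,e_\alpha(m)\},\ \beta\ge\omega\}, \]
where $\max\emptyset=0$. We distinguish two cases, and establish (\ref{goal}) in each.

\subsubsection{Case 1}

Assume that for each $q\in C$ some $r\in\omega^\omega$ eventually dominates $G^\alpha_q$ for all infinite $\alpha<\omega_1$. The argument in this case follows the idea of Todorcevic's theorem on analytic gaps \cite{To}.

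Let $X$ be the $\bD$-set of all such pairs $(q,r)$. For infinite $\beta$ let $H_{(q,r)}(\beta)$ be the least $n$ such that $g^\beta_q(m)\le r(m)$ for all $m\ge n$. It exists, since $g_q^\beta(m)\le G_q^{\beta+1}(m)$ for large $m$. For finite $\beta$ put $H_{(q,r)}(\beta)=0$.

Suppose that alternative (B) holds, with $\alpha$ and $\mathcal S$. Using (B2) and (B1), choose successive extensions $t_i\in\mathcal S$, with lengths tending to infinity, such that $t_i$ assigns to some $\beta_i<\alpha$ an integer
\[ n_i>\max\{i,e_\alpha^{-1}(\beta_i)\}. \]
Let $(q,r)\in X$ be the limit given by (L), and put $m_i=n_i-1$. By the minimality of $n_i=H_{(q,r)}(\beta_i)$ we have $r(m_i)<g_q^{\beta_i}(m_i)$. Since $e_\alpha^{-1}(\beta_i)\le m_i$, we also have $g_q^{\beta_i}(m_i)\le G_q^\alpha(m_i)$. As $m_i\ge i$, the real $r$ does not eventually dominate $G^\alpha_q$. This contradicts $(q,r)\in X$.

So (A) holds. For $t\in D_0$ put $b_t(\beta)=\max(h_t(\beta)\cap\omega)$ and
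\[ U_t=\{u<\omega_1\mid e_\beta^{-1}(u)<b_t(\beta)\text{ for all sufficiently large }\beta<\omega_1\}. \]
The set $U_t$ is finite. Otherwise a single $\beta$ would satisfy $e_\beta^{-1}(u)<b_t(\beta)$ for infinitely many $u$.

Our indices are the pairs $(t,f_0)$, ordered lexicographically, where $t\in D_0$ and $f_0$ is a finite partial function from $\omega_1$ to $\omega_1$. Fix an index. For $\rho\in\omega^{\le\omega}$, call an ordinal $\gamma<\omega_1$ \emph{$\rho$-admissible at $u$} if both of the following hold:
\begin{itemize}
\item if $u\in\dom f_0$, then $\gamma=f_0(u)$;
\item if $\beta>u,\gamma$ is infinite and countable, and $m=e_\beta^{-1}(u)$ satisfies $b_t(\beta)\le m<|\rho|$, then $e_\beta^{-1}(\gamma)\le\rho(m)$.
\end{itemize}
Let $\tau_{t,f_0}$ be the tree of pairs $(s,\rho)$ of finite sequences of equal length with the following property: for every finite $a\subseteq\omega_1$ there is $f:a\to\omega_1$ such that $(s,f)\in\mathcal V$ and each $f(u)$ is $\rho$-admissible at $u$. Only quantifiers over countable ordinals occur in this definition, so these trees form an indexed family.

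We claim that $p[\tau_{t,f_0}]\subseteq C$ if $U_t\subseteq\dom f_0$. Let $(q,r)$ be a branch. We first show:
\begin{itemize}
\item[$(\ast)$] If $\gamma_n$ is $r\res n$-admissible at $u$ for every $n$, then $\{\gamma_n\mid n<\omega\}$ is finite.
\end{itemize}
This is clear for $u\in\dom f_0$. Otherwise $u\notin U_t$, so there is an infinite countable $\beta$ above $u$ and all $\gamma_n$ such that $m=e_\beta^{-1}(u)\ge b_t(\beta)$. Then $e_\beta^{-1}(\gamma_n)\le r(m)$ for all $n>m$, which proves $(\ast)$.

By $(\ast)$, the set $A(u)$ of ordinals which are $r$-admissible at $u$ is finite. Fix a finite $a$, and for each $n$ choose a function on $a$ witnessing $(q\res n,r\res n)\in\tau_{t,f_0}$. By $(\ast)$, one function $f$ is chosen infinitely often. Then $f\in\prod_{u\in a}A(u)$ and $(q\res n,f)\in\mathcal V$ for all $n$. By compactness of $\prod_{u<\omega_1}A(u)$, the point $q$ has a witness. This proves the claim.

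Finally let $q\in C$. Choose $r$ with $(q,r)\in X$, choose $t$ for $(q,r)$ as in (A), and put $f_0=F_q\res U_t$. Since $H_{(q,r)}(\beta)\le b_t(\beta)$ for all $\beta$, each $F_q(u)$ is $r$-admissible at $u$. So $(q,r)\in[\tau_{t,f_0}]$, and (\ref{goal}) holds.

\subsubsection{Case 2}

Assume that for some $q_0\in C$ the functions $G^\alpha_{q_0}$ have no common eventual bound. We use them as keys for coding reals. Coding with fast growing functions is familiar from \cite{GS} and \cite{VW}. For infinite $\iota<\omega_1$ put
\[ d_\iota(n)=n+1+\max_{m\le n}G^\iota_{q_0}(m). \]
These increasing functions have the following property.
\begin{itemize}
\item[$(\ast\ast)$] Given infinite sets $O_i\subseteq\omega$ and functions $b_i:O_i\to\omega$ for $i<\omega$, there is $\iota$ such that for every $i$, infinitely many $v\in O_i$ satisfy $b_i(v)\le d_\iota(v)$.
\end{itemize}
Indeed, choose $d_\iota$ which exceeds $\max_{i\le n}b_i(\min(O_i\setminus n))$ at infinitely many $n$. For such an $n\ge i$, take $v=\min(O_i\setminus n)$.

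Given $g,d,d'\in\omega^\omega$ and $v_0<\omega$, put $m_0=-1$ and define recursively
\[ m_{i+1}=\text{the least }m>m_i\text{ with }g(m)>d(v_i),\qquad v_{i+1}=g(m_{i+1}). \]
Let $\operatorname{Dec}(g,d,d',v_0)\in2^\omega$ have the digit $1$ at $j$ if and only if $v_{2j+2}$ is defined and exceeds $d'(v_{2j+1})$.

Let $X$ be the $\bD$-set of pairs $(q,r)\in C\times2^\omega$ such that
\[ r\ne\operatorname{Dec}(g_q^{\alpha,\beta},d_\iota,d_{\iota'},v_0) \]
for all infinite countable $\alpha,\beta,\iota,\iota'$ and all $v_0<\omega$. For fixed $q$, the reals on the right form an indexed family. So by Corollary \ref{notall}, every $q\in C$ has some $r$ with $(q,r)\in X$. Put $H_{(q,r)}=F_q$.

Suppose that (B) holds, with $\alpha$ and $\mathcal S$. Fix an infinite countable $\beta$ above all values assigned by members of $\mathcal S$. Say that a node \emph{puts $v$ at $m$} if it assigns $e_\beta(v)$ to $e_\alpha(m)$. For $t\in\mathcal S$ make the following definitions.
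\begin{itemize}
\item $m(t)$ is the least $m$ at which the extensions of $t$ in $\mathcal S$ put infinitely many values, and $O(t)$ is the set of these values. This makes sense by (B2).
\item $b(t)$ is a bound for the finitely many values which the extensions of $t$ in $\mathcal S$ put at places $m<m(t)$.
\item For $v\in O(t)$, $t[v]\in\mathcal S$ is a longer extension of $t$ which puts $v$ at $m(t)$ and puts some value at each $m<m(t)$. It exists by (B1). Note that $m(t[v])>m(t)$.
\end{itemize}
By $(\ast\ast)$ there is $d=d_\iota$ such that for each $t\in\mathcal S$ the set
\[ O'(t)=\{v\in O(t)\mid b(t[v])\le d(v)\} \]
is infinite. For $v\in O'(t)$ let $c(t,v)$ be the least element of $O'(t[v])$ above $d(v)$. By $(\ast\ast)$ again, there is $d'=d_{\iota'}$ such that for each $t\in\mathcal S$ the set
\[ O''(t)=\{v\in O'(t)\mid c(t,v)\le d'(v)\} \]
is infinite.

Start with any $t_0\in\mathcal S$ and with $v_0=b(t_0)$. We choose $v_{i+1}\in O'(t_i)$ above $d(v_i)$ and put $t_{i+1}=t_i[v_{i+1}]$, by the following rules.
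\begin{itemize}
\item If $i=2j$, choose $v_{i+1}$ in $O''(t_i)$.
\item If $i=2j+1$, then $t_i$ has length greater than $j$, so it determines the digit $r(j)$ of the limit. If this digit is $0$, take $v_{i+1}=c(t_{i-1},v_i)$, which is at most $d'(v_i)$. If it is $1$, choose $v_{i+1}>d'(v_i)$.
\end{itemize}
Let $(q,r)\in X$ be the limit given by (L), and put $g=g_q^{\alpha,\beta}$. For every $i$ we have
\[ g(m)\le b(t_i)\le d(v_i)\ \text{ for }m<m(t_i),\qquad g(m(t_i))=v_{i+1}>d(v_i). \]
So the recursion defining $\operatorname{Dec}(g,d,d',v_0)$ finds the places $m_{i+1}=m(t_i)$ and the values $v_{i+1}$. Hence its output is $r$. This contradicts $(q,r)\in X$.

So (A) holds. For $t\in D_0$ let $\tau_t$ be the tree of all $(s,\rho)$ of equal finite length with the following property: for every finite $a\subseteq\omega_1$ there is $f\in\prod_{u\in a}h_t(u)$ with $(s,f)\in\mathcal V$. These trees form an indexed family. By compactness of $\prod_{u<\omega_1}h_t(u)$, every point of $p[\tau_t]$ has a witness and so lies in $C$. By (A), each $q\in C$ lies in some $p[\tau_t]$. Thus (\ref{goal}) holds, and Theorem \ref{cover} is proved.\hfill$\Box$

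\medskip
Some $\bP^1_2$-set has a projection which is not $\bD^1_3$. So Lemma \ref{rep2} gives:

\begin{corollary}\label{no3}
If $\bP^1_3$ has the scale property, then there is no $\bD^1_3$ transversal.
\end{corollary}

\section{Proving the main theorem}

In Sections 4.1 and 4.2 we assume that $\bP^1_3$ has the scale property and that $z$ is a real without a sharp.

\subsection{Reading collapses off a scale}

We consider sets $A$ of triples $(\theta,s,\sigma)$, where $\omega\le\theta<\omega_1$, $s\in\theta^{<\omega}$ and $\sigma\in(2\times2)^{<\omega}$. For $w\in\WO$ of infinite type and $s\in\omega^{<\omega}$, let $s^w$ be the sequence of ranks in $w$ of the entries of $s$. We say that $A$ is \emph{$\bD^1_j$ in the codes} if the set $\{(w,s,\sigma)\mid(|w|,s^w,\sigma)\in A\}$ is $\bD^1_j$.

\begin{lemma}\label{constr}
Let $j\ge3$, let $A$ be $\bD^1_j$ in the codes, and let $x$ be a real with $\omega_1^{L[A,x]}=\omega_1$. Then there is a $\bD^1_j$ transversal.
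\end{lemma}

\begin{proof}
Let $w_\alpha$ be the first element of $\WO$ of type $\alpha$ in the canonical wellorder of $L[A,x]$. By condensation, each real of $L[A,x]$ lies in $L_\gamma[A\cap L_\beta,x]$ for some countable $\beta,\gamma$, and hence in $L_{\omega_1}[A,x]$.

The set of reals which code a countable limit level of $L[A,x]$, together with its predicate, is $\bD^1_j$. Indeed, it is defined by wellfoundedness, a first order condition, and countably many instances of the definition of $A$. Each such level is an initial segment of the canonical wellorder. So $Z=\{w_\alpha\mid\alpha<\omega_1\}$ is $\bS^1_j$. A real $w\in\WO$ is outside $Z$ if and only if $Z$ contains another real of the same type. So $Z$ is $\bD^1_j$.
\end{proof}

Taking $A=\emptyset$ and using Corollary \ref{no3}, we see that every $L[x]$ has only countably many reals. Let $B$ be the $\bP^1_2$-set of pairs $p=(y,r)\in2^\omega\times2^\omega$ such that
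\begin{itemize}
\item $y$ codes a wellorder of $\omega$, and
\item every real of $L[z,y]$ is one of the columns $(r)_n$ of $r$.
\end{itemize}
For each infinite $\theta<\omega_1$, the set $B^\theta=\{(y,r)\in B\mid|y|=\theta\}$ is nonempty. Fix a $\bD^1_3$-scale $(\varphi_j)$ on $B$.

We use the scale to choose points of $B^\theta$ in a way which does not depend on any code for $\theta$. The device is close to the games on trees of scales in \cite{BK}. For $s\in\theta^{n}$ and $p=(y,r)\in B^\theta$ put
\[ d_s(p)=\big(\varphi_i(p),\,y(i),\,r(i),\,k_i\big)_{i<n}, \]
where $k_i$ is the integer of rank $s(i)$ in $y$. Let $B^\theta_s$ be the set of $p\in B^\theta$ for which $d_s(p)$ is lexicographically least. This set is nonempty, and $B^\theta_{s'}\subseteq B^\theta_s$ whenever $s\subseteq s'$. All members of $B^\theta_s$ have the same restriction to $n$, which we call $\sigma^\theta_s$. Put
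\[ A=\{(\theta,s,\sigma^\theta_s)\mid\omega\le\theta<\omega_1,\ s\in\theta^{<\omega}\}. \]

\begin{lemma}\label{collapse}
For every infinite $\theta<\omega_1$ we have $(\theta^+)^{L[z]}<(\theta^+)^{L[A,z]}$.
\end{lemma}

\begin{proof}
Let $M=L[(\sigma^\theta_s\mid s\in\theta^{<\omega}),z]$, which is an inner model of $L[A,z]$. There is a real $x$ such that $M\subseteq L[x]$ and $\theta$ is countable in $L[x]$. So $M$ has only countably many subsets of $\theta$, and there is a surjection $g:\omega\to\theta$ which is $\operatorname{Col}(\omega,\theta)$-generic over $M$. Let
\[ (y,r)=\bigcup_n\sigma^\theta_{g\res n}\in M[g]. \]
Choose $p_n\in B^\theta_{g\res n}$. These points converge to $(y,r)$, and $\varphi_i(p_n)$ is constant for $n>i$. So $(y,r)\in B$.

For $n>i$, the integer $k_i$ of rank $g(i)$ in the first coordinate of $p_n$ does not depend on $n$. Therefore $g(i)\mapsto k_i$ is an order embedding of $\theta$ into $y$. So $\theta$ is countable in $L[z,y]$, and $(\theta^+)^{L[z]}\le\omega_1^{L[z,y]}$. Since $r\in M[g]$ lists all reals of $L[z,y]$, we also have
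\[ \omega_1^{L[z,y]}<\omega_1^{M[g]}=(\theta^+)^M\le(\theta^+)^{L[A,z]}.\qedhere \]
\end{proof}

As in Woodin's argument \cite{Woodin}, this conflicts with Jensen's covering lemma unless $\omega_1$ is small in $L[A,z]$.

\begin{lemma}\label{small}
There is a real $x$ with $\omega_1^{L[A,x]}=\omega_1$.
\end{lemma}

\begin{proof}
Let $N=L[A,z]$. As $z^\#$ does not exist, the covering lemma \cite{DJ}, relativized to $z$ and applied in $N$, gives $(\theta^+)^{L[z]}=(\theta^+)^N$ for $\theta=\aleph_\omega^N$. By Lemma \ref{collapse}, $\theta$ is uncountable. Since $\omega_1$ is regular in $N$, it equals $\aleph_{n+1}^N$ for some $n<\omega$. Let $x$ code $z$ and a wellorder of $\omega$ of type $\aleph_n^N$.
\end{proof}

\subsection{The chosen points are unbounded in the norm}

Let $Q(w,s,p)$ say that $w\in\WO$ has infinite type and $p\in B^{|w|}_{s^w}$. This relation is $\bP^1_3$. Indeed, it says that $p\in B^{|w|}$ and that $d_{s^w}(p)\le d_{s^w}(p')$ for all $p'\in B^{|w|}$, and the comparison is $\bD^1_3$. We have
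\[ (|w|,s^w,\sigma)\in A\iff\exists p\,\big(Q(w,s,p)\wedge\sigma=p\res|s|\big). \]
As $\sigma$ is determined by $w$ and $s$, the set $A$ is $\bD^1_4$ in the codes. So Lemmas \ref{constr} and \ref{small} give a $\bD^1_4$ transversal, which we fix.

Let $P\subseteq2^\omega$ be a complete $\bP^1_3$-set with a $\bP^1_3$-norm.

\begin{lemma}\label{cofinal}
There is a $\bD^1_4$-function $\theta\mapsto c_\theta$ from $\omega_1$ to $P$ such that $P=\bigcup_{\theta<\omega_1}P_{c_\theta}$.
\end{lemma}

\begin{proof}
Choose a continuous $h$ with $Q=h^{-1}[P]$. Say that $c\in P$ \emph{suffices} for an infinite $\theta<\omega_1$ if every element of $\theta^{<\omega}$ has the form $s^w$ for some $w,s,p$ with $|w|=\theta$ and $h(w,s,p)\in P_c$. Only countably many triples are needed for a given $\theta$. So by (P1), for each $\theta$ some $c$ suffices.

No single $c$ suffices for all $\theta$. For otherwise $(|w|,s^w,\sigma)\in A$ would be equivalent to
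\[ \exists w',s',p\;\big(|w'|=|w|\wedge(s')^{w'}=s^w\wedge h(w',s',p)\in P_c\wedge\sigma=p\res|s|\big). \]
This is $\bS^1_3$, so $A$ would be $\bD^1_3$ in the codes. Lemmas \ref{constr} and \ref{small} would then give a $\bD^1_3$ transversal, contradicting Corollary \ref{no3}.

The relation ``$c\in P$ and $c$ suffices for $|w|$'' is $\bS^1_4$. The scale property for $\bP^1_3$ gives $\bS^1_4$-uniformization \cite[4E]{Mo}. Uniformize the relation, and for infinite $\theta$ let $c_\theta$ be the value at $w_\theta$. For finite $\theta$ put $c_\theta=c_\omega$. This function is total and has a $\bS^1_4$ graph, so it is $\bD^1_4$.

Any $c\in P$ fails to suffice for some $\theta$. Then $P_{c_\theta}\not\subseteq P_c$, and so $c\in P_{c_\theta}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\bP^1_3$ has the scale property, and suppose that some real has no sharp. We have just obtained a $\bD^1_4$ transversal and the function of Lemma \ref{cofinal}. We show that both (1) and (2) fail.

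By Lemma \ref{rep4}, every $\bP^1_4$-set has a closed representation at level $5$. If $\bP^1_5$ had the scale property, Theorem \ref{cover} would make every $\bS^1_5$-set $\bD^1_5$, which is false. So (1) fails.

The range of a $\bP^1_3$-norm on a complete $\bP^1_3$-set has order type $\boldsymbol{\delta}^1_3$ \cite[4C.14]{Mo}. By Lemma \ref{cofinal} this ordinal has cofinality at most $\omega_1$, and by (P1) its cofinality is uncountable. So (2) fails.

Thus under the hypotheses of the theorem every real has a sharp. Let $a$ be a real parameter for a $\bP^1_3$-norm on a universal $\bP^1_3$-set. For every $x$ which computes $a$, the class $\Pi^1_3(x)$ has the prewellordering property, so $\Sigma^1_3(x)$ has the separation property. Theorem \ref{steel} now gives $\bD^1_2$-determinacy.
\end{proof}

Two questions remain open. The first is whether the scale property for $\bP^1_3$ suffices without (1) or (2). In a counterexample, $\boldsymbol{\delta}^1_3$ would have a $\bD^1_4$-definable cofinal sequence of length $\omega_1$, and there would be a $\bD^1_4$ transversal but no $\bD^1_3$ one. The second is whether the periodic pattern of scales implies full projective determinacy. Our argument stops at the first Woodin cardinal.

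\end{document}
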